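\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{claim}[subsection]{Claim}
\newtheorem{example}[subsection]{Example}
\def\BC{\mathbb{C}}\def\BF{\mathbb{F}}\def\BN{\mathbb{N}}\def\BZ{\mathbb{Z}}
\def\CA{\mathcal{A}}\def\CC{\mathcal{C}}\def\CE{\mathcal{E}}\def\CF{\mathcal{F}}
\def\CG{\mathcal{G}}\def\CH{\mathcal{H}}\def\CM{\mathcal{M}}\def\CP{\mathcal{P}}
\def\CR{\mathcal{R}}\def\CT{\mathcal{T}}\def\CU{\mathcal{U}}\def\fg{\mathfrak{g}}
\def\bv{\mathbf{v}}\def\bw{\mathbf{w}}\def\bk{\mathbf{k}}\def\bl{\mathbf{l}}\def\bn{\mathbf{n}}
\def\hV{\widehat{V}}\def\ve{\varepsilon}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\ct}{ct}
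\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\ev}{ev}

\begin{document}

\title{Shuffle algebras for quivers and Poisson traces on Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the degree zero Poisson homology of the Coulomb branch of any good quiver gauge theory is isomorphic, as a graded vector space, to the intersection cohomology of its Higgs branch. This settles a conjecture of Proudfoot for these Coulomb branches. We also show that the dimension of the space of traces on the quantized Coulomb branch is independent of all parameters, which gives new cases of a conjecture of Etingof and Schedler. Both results follow by identifying the cocenter with a space of shuffle elements cut out by degree bounds.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $Q$ be a quiver with finite sets of vertices $I$ and edges $E$, with no restriction on loops or parallel edges. Two vectors $\bv,\bw\in\BN^I$ (where $0\in\BN$) determine a group and a representation:
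$$
G_{\bv}=\prod_{i\in I}GL_{v_i},\qquad
\mathbf{N}=\bigoplus_{(i\to j)\in E}\mathrm{Hom}(\BC^{v_i},\BC^{v_j})\oplus\bigoplus_{i\in I}\mathrm{Hom}(\BC^{w_i},\BC^{v_i}).
$$
Two affine Poisson varieties are attached to this pair. The Higgs branch $X_H$ is the Hamiltonian reduction of $T^*\mathbf{N}$ by $G_\bv$, that is, the affine Nakajima quiver variety. The Coulomb branch $X_C$ was defined in \cite{BFN1}. Writing $(\cdot,\cdot)$ for the symmetric Cartan form of $Q$, one calls the theory \textbf{good} if:
\begin{equation}\label{good}
\bw\cdot\bk-(\bk,\bv-\bk)\geq 2\qquad\text{for all }0\neq\bk\leq\bv\text{ in }\BN^I.
\end{equation}
In this case $X_C$ and $X_H$ are both cones, and they form the main class of examples of symplectic duality \cite{BLPW}. The degree zero Poisson homology:
$$
HP_0(X_C)=\BC[X_C]\big/\{\BC[X_C],\BC[X_C]\}
$$
is dual to the space of Poisson traces. Proudfoot conjectured in \cite[Section 3]{P} that $HP_0$ of a symplectic cone is the intersection cohomology of the dual cone. We prove this for all good quiver Coulomb branches.

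\begin{theorem}\label{thm:intro}
\emph{(Theorem \ref{thm:ih})} For any good $(Q,\bv,\bw)$, there is an isomorphism of graded vector spaces $HP_0(X_C)\cong IH^*(X_H)$.
\end{theorem}

\subsection{}
The quantized Coulomb branch $\CA$ is an algebra over the polynomial ring $R$ in $\hbar$ and the masses. Its cocenter:
$$
\CT=\CA\big/\hbar^{-1}[\CA,\CA]
$$
specializes to $HP_0(X_C)$ at the origin, and to the Hochschild homology $HH_0$ of the corresponding quantization at any point with $\hbar\neq0$. In Definition \ref{def:weight} we introduce an explicit module $\CC$ of symmetric rational functions. Theorem \ref{thm:intro} is a specialization of the following.

\begin{theorem}\label{thm:intro2}
\emph{(Theorems \ref{thm:main} and \ref{thm:ih})} For any good $(Q,\bv,\bw)$, we have isomorphisms of graded $R$-modules $\CT\cong\CC\cong IH^*(X_H)\otimes R$.
\end{theorem}

Thus the space of traces on any of these quantizations has dimension $\dim IH^*(X_H)$. This applies in particular to the truncated shifted Yangians of type ADE with dominant shift. It also yields the conjecture of Etingof and Schedler \cite{ES3} on $HP_0$ whenever $X_C$ has a smooth mass deformation (Corollary \ref{cor:special}).

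Proudfoot proved his conjecture for hypertoric varieties \cite{P}. The space $HP_0$ has also been computed for Slodowy slices in nilpotent cones \cite{ES1,BS} and for symmetric powers of Kleinian singularities \cite{ES2}. The graded Poisson--de Rham homology of type A S3-varieties was computed in \cite{PS} assuming the conjecture. We know of no earlier proof for all slices in affine Grassmannians, nor for any general class of wild quivers.

The companion conjecture of Hikita compares $H^*$ of a quiver variety with the fixed point scheme of $X_C$. Its equivariant form was recently proved for all quivers in \cite{OA}, and its $K$-theoretic and quantum forms are studied in \cite{DK,KMP,DKK}. The quantum form concerns traces twisted by a regular element $z$ of a torus. Ordinary traces correspond to $z=1$, where the relevant differential equation is singular, and most of our work takes place at this point. We do not use Hikita's conjecture. We also make no claim about theories that are not good, or about $HP_0(X_H)$.

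\subsection{}
Part of our argument parallels Negu\c{t}'s proof that the shuffle algebra of a doubled quiver is determined by wheel conditions \cite[Section 3]{N}. A key step there is that a contour integral of an unsymmetrized shuffle product depends only on the symmetrization, because it is a sum of residues along strings of variables. Linear relations are then controlled by straightening words. In Proposition \ref{prop:psi} we show analogously that a product of monopole operators depends only on the corresponding shuffle product, because each of its coefficients is one such residue. This moves the study of traces into the shuffle algebra, and a straightening argument (Lemma \ref{lem:straight}) shows that no relations are lost.

Several other ingredients have precedents. Maps from shuffle algebras to Coulomb branches by specialization along strings appear in \cite{FT,T,JN2,MW}. Twisted traces were organized into a $D$-module in \cite{KMP}. Degree bounds at infinity come from \cite{JN1,JN2}, and in the abelian case $\CC$ is the internal zonotopal space of \cite{HR}. The operator of Proposition \ref{prop:casimir} is modeled on Kostant's Laplacian \cite{K}, and the proof of Proposition \ref{prop:free} is a standard Hopf module argument. The isomorphism $\CT\cong\CC$ uses only the description of $\CA$ in \cite{BFN1,BFN2}. The comparison with $IH^*$ uses the results of \cite{CB,D,DHS,JN2} stated in Section \ref{sec:ih}.

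\subsection{}
The remaining sections are arranged as follows.
\begin{itemize}[leftmargin=*]
\item Section \ref{sec:coulomb} recalls $\CA$ and relates it to a bimodule $\CM$ over the shuffle algebra.
\item Section \ref{sec:degree} filters $\CM$ by growth at infinity and constructs a Casimir operator.
\item Section \ref{sec:twist} uses twisted traces to prove that $\CT\cong\CC$.
\item Section \ref{sec:ih} identifies $\CC$ with intersection cohomology and specializes the parameters.
\end{itemize}

\section{Coulomb branches of (framed) quivers}\label{sec:coulomb}

\subsection{}
Let $Q^+$ be obtained from $Q$ by adding a vertex $\infty$ and $w_i$ edges $\infty\to i$ for each $i$. Set $R=\BC[\hbar,u_e]$, where $e$ runs over the edges of $Q^+$, and let $\BF$ be its fraction field. For vertices $i,j$ of $Q^+$, define:
$$
\phi_{ij}(s)=s^{-\delta_{ij}}\prod_{e:i\to j}(-s-u_e),\qquad
\zeta_{ij}(s)=\phi_{ij}(s)\,\phi_{ji}(-s-\hbar).
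$$
Let $N_{ij}=N_{ji}$ be the degree of $\zeta_{ij}$. Note that $\phi_{i\infty}=1$ for $i\in I$, and that:
\begin{equation}\label{flip}
\zeta_{ij}(s-\hbar)=\zeta_{ji}(-s).
\end{equation}

Let $V=\bigsqcup_i V_i$, where $V_i$ is an ordered set of $v_i$ indices of color $i$. Let $W=\prod_i\mathfrak{S}_{v_i}$. We attach a variable $x_a$ to each $a\in V$. We also allow an index $\infty$, of color $\infty$ and with $x_\infty=0$, and write $\widehat{S}=S\sqcup\{\infty\}$. Indices used as subscripts of $\phi,\zeta,N$ stand for their colors. For disjoint $A,B\subset\hV$, put:
$$
\zeta(A,B)=\prod_{a\in A,\,b\in B}\zeta_{ab}(x_a-x_b),\qquad N(A,B)=\sum_{a\in A,\,b\in B}N_{ab},
$$
and define $\phi(A,B)$ likewise. Condition \eqref{good} says that $N(S,\hV\setminus S)\geq2$ for all non-empty $S\subset V$. We will not assume it until Corollary \ref{cor:casimir}.

For $\lambda\in\BZ^V$, set $\lambda_\infty=0$ and $\dim\lambda=(\sum_{a\in V_i}\lambda_a)_{i\in I}$. For $\bk\in\BZ^I$, set $|\bk|=\sum_i k_i$. We write $\ve_S$ for the indicator vector of $S\subset V$, and $\dim S=\dim\ve_S$. The vector $\lambda$ is \textbf{dominant} if it is non-increasing on each $V_i$. Its \textbf{height} is $\hgt\lambda=\sum_i\sum_{a<b\in V_i}|\lambda_a-\lambda_b|$.

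\subsection{}
Consider difference operators $X=\sum_\lambda X_\lambda D^\lambda$ with coefficients in $\BF(x_a)_{a \in V}$, where $D^\lambda f(x)=f(x+\hbar\lambda)D^\lambda$. We abbreviate $D^S=D^{\ve_S}$, and call $\ct X=X_0$ the constant term. Define:
$$
\theta_\lambda=\prod_{a,b\in\hV}\ \prod_{0\leq n<\lambda_a-\lambda_b}\phi_{ab}(x_a-x_b+n\hbar)\cdot D^\lambda,\qquad
A_\lambda=R[x]^{W_\lambda},\qquad \CG_\lambda=A_\lambda\theta_\lambda=\theta_\lambda A_\lambda,
$$
where $W_\lambda$ is the stabilizer of $\lambda$. Let $P=R[x]^W$. In the following statement, $u_e$ is the mass of the edge $e$, up to a sign and a shift by $\hbar/2$.

\begin{theorem}\label{thm:bfn}
\emph{(\cite[Sections 3, 5, 6]{BFN1}, \cite[Appendix A]{BFN2})} We have $[\CA,\CA]\subset\hbar\CA$, and $\CA\otimes_R\BC$ with the bracket $\hbar^{-1}[\cdot,\cdot]$ is the Poisson algebra $\BC[X_C]$. The algebra $\CA$ embeds into $W$-invariant difference operators. It is $\BZ^I$-graded, with $\CA_\bk$ supported on $\dim\lambda=\bk$. Moreover:
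\begin{enumerate}[label=\emph{(\alph*)}]
\item if $\lambda=\pm\ve_S$ and $g\in\CG_\lambda$, then $\sum_{w\in W/W_\lambda}w(g)\in\CA$;
\item if $X\in\CA$, and $\lambda$ is dominant and of maximal height in the support of $X$, then $X_\lambda D^\lambda\in\CG_\lambda$.
\end{enumerate}
\end{theorem}

Let $\CF^\pm$ be the span of the operators in (a), the case $S=\varnothing$ included. We say that elements of $\CA_\bk$ have \textbf{degree} $|\bk|$.

Filter $\CA$ by the maximal height of the support. The \textbf{leading term} of $X$ is the sum of the terms in (b). Height is subadditive, and if $\lambda+\mu$ is dominant of height $\hgt\lambda+\hgt\mu$, then $\lambda$ and $\mu$ are dominant. So leading terms multiply, and $\mathrm{gr}\,\CA$ embeds into $\CG=\bigoplus_{\lambda\text{ dominant}}\CG_\lambda$.

Call $\lambda$ and $\mu$ \textbf{compatible} if $(\lambda_a-\lambda_b)(\mu_a-\mu_b)\geq0$ for all $a,b\in\hV$. In this case $\theta_\lambda\theta_\mu=\theta_{\lambda+\mu}$. For dominant $\lambda$ and $\mu$, the rings $A_\lambda$ and $A_\mu$ generate $A_{\lambda+\mu}$, since a power sum over a block of $\lambda+\mu$ is a difference of power sums over two initial segments. Hence:
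\begin{equation}\label{factor}
\CG_\lambda\CG_\mu=\CG_{\lambda+\mu}\qquad\text{for compatible dominant }\lambda,\mu.
\end{equation}
Every dominant $\lambda$ is the sum of its \textbf{columns} $\ve_{\{\lambda\geq n\}}$ and $-\ve_{\{\lambda\leq-n\}}$ for $n\geq1$, and any two partial sums of columns are compatible. Therefore $\mathrm{gr}\,\CA=\CG$. We write $\lambda^+=\max(\lambda,0)$ and $\lambda^-=\min(\lambda,0)$.

Let $\CA^+$, $\CA^-$ and $\CA'$ consist of the elements supported on $\lambda\geq0$, $\lambda\leq0$ and $\lambda\geq-1$ respectively, all inequalities being entrywise. By \eqref{factor} and induction on height (cf. \cite{W}):
\begin{equation}\label{triangular}
\CA^\pm\text{ is generated by }\CF^\pm,\qquad\CA=\CA^-\CA^+,\qquad\CA'=\CF^-\CA^+.
\end{equation}

\subsection{}
A \textbf{letter} of dimension $\bk\in\BN^I$ is a color-symmetric polynomial over $R$ in $k_i$ variables of each color $i$. A \textbf{word} is a sequence of letters $\mathbf{g}=(g_1,\dots,g_r)$, at most one of which is marked as framed. Its shuffle product is the rational function:
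\begin{equation}\label{shuffle}
F_{\mathbf{g}}=\sum_{S_1\sqcup\dots\sqcup S_r}\ \prod_j g_j(x_{S_j})\prod_{j<j'}\zeta(S_j^\circ,S_{j'}^\circ).
\end{equation}
The sum runs over all ways of distributing the variables among the letters. We set $S_j^\circ=\widehat{S}_j$ if $g_j$ is framed, and $S^\circ_j=S_j$ otherwise.

Let $\CH=\bigoplus\CH_\bk$ be the span of the $F_{\mathbf{g}}$ without a framed letter, and let $\CM=\bigoplus\CM_\bk$ be the span of those with one. Concatenation induces the shuffle product $*$, which makes $\CH$ an algebra and $\CM$ an $\CH$-bimodule. Both are stable under multiplication by symmetric polynomials. Let $\CH_{>0}=\bigoplus_{\bk\neq0}\CH_\bk$, and let $\tau$ be the automorphism of $\CH$ which adds $\hbar$ to every variable. Framed one-letter words give an inclusion $P\subset\CM_\bv$.

To a letter $g$ of dimension $\bk$, we attach the operator:
$$
\mathsf{E}(g)=\sum_{S\subset V,\ \dim S=\bk}g(x_S)\,\phi(S^\circ,V\setminus S)\,D^S.
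$$
If $g$ is unframed, then $\mathsf{E}(g)\in\CF^+$ and $D^V\mathsf{E}(g)D^{-V}=\mathsf{E}(\tau g)$. If $g$ is framed, then $\mathsf{E}(g)D^{-V}\in\CF^-$.

\begin{proposition}\label{prop:psi}
There is a well-defined $R$-linear map:
$$
\Psi:\CM_\bv\to\CA'_0,\qquad\Psi(F_{\mathbf{g}})=\mathsf{E}(g_1)\cdots\mathsf{E}(g_r)D^{-V}.
$$
It satisfies $\ct\circ\Psi=\mathrm{id}$, and it is the identity on $P$.
\end{proposition}

\begin{proof}
The operator on the right lies in $\CA'_0$ by the formulas just given. Let $\delta=\prod(x_a-x_b+\hbar)$, the product being over ordered pairs $a\neq b$ of the same color. Then $\delta F_{\mathbf{g}}$ is a symmetric polynomial. For $\lambda\in\BN^V$ with $\dim\lambda=\bv$, let $\mathrm{Res}_\lambda F_{\mathbf{g}}$ be its value on the strings:
$$
x_a,\ x_a+\hbar,\ \dots,\ x_a+(\lambda_a-1)\hbar\qquad(a\in V).
$$

\begin{claim}\label{claim:strings}
$\mathrm{Res}_\lambda F_{\mathbf{g}}$ is $c_\lambda$ times the coefficient of $D^\lambda$ in $\mathsf{E}(g_1)\cdots\mathsf{E}(g_r)$, where $c_\lambda$ is a non-zero rational function independent of $\mathbf{g}$.
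\end{claim}

The Claim shows that $\Psi$ is well-defined. To prove it, specialize \eqref{shuffle} term by term. If $y$ and $y+\hbar$ lie in one string, then a factor of $\delta$ vanishes. This zero is cancelled by a pole of $\zeta$ precisely when $y$ is given to a strictly earlier letter than $y+\hbar$. So the surviving terms correspond to sequences of subsets $S_j\subset V$ with $\sum_j\ve_{S_j}=\lambda$, where $S_j$ records the strings that meet the $j$-th letter. The same sequences index the terms of the coefficient of $D^\lambda$, and the factors $g_j$ agree on the two sides.

The factors internal to a string, and the factors of $\delta$ between different strings, are non-zero and depend only on $\lambda$. It remains to compare the factors $\phi_{ab}$ for $a\neq b$. Let $y$ be the entry of the string of $a$ that is given to the $j$-th letter. Here we regard $\infty$ as a string of length one, given to the framed letter. Suppose that $n$ entries of the string of $b$ go to earlier letters, and put $\varphi_l=\phi_{ab}(y-x_b-l\hbar)$.

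The operator contributes $\varphi_n$ if $b\notin S_j$, and $1$ otherwise. The shuffle product contributes $\varphi_1\cdots\varphi_n$ from the earlier entries. From the later entries it contributes $\varphi_n\cdots\varphi_{\lambda_b-1}$ if $b\notin S_j$, and $\varphi_{n+1}\cdots\varphi_{\lambda_b-1}$ otherwise. In both cases the ratio is $\varphi_0^{-1}\prod_{0\leq l<\lambda_b}\varphi_l$, which proves the Claim.

For $\lambda=\ve_V$ this ratio is $1$, so $c_\lambda=\delta$ and $\ct\circ\Psi=\mathrm{id}$. Finally, $\mathsf{E}(g)=gD^V$ for a framed letter $g\in P$.
\end{proof}

\subsection{}
For $0\neq\bk\leq\bv$, a \textbf{flow} of dimension $\bk$ is a family of functions:
$$
G_S=\eta(x_{V\setminus S};x_S)\,\zeta(\hV\setminus S,S)\qquad(S\subset V,\ \dim S=\bk),
$$
where $\eta\in\CM_{\bv-\bk}\otimes_R\CH_\bk$. A general flow $G$ is a collection of flows $G^\bk$, one in each dimension. Let $\tau_S$ be the substitution that adds $\hbar$ to $x_a$ for all $a\in S$. If $\eta=F\otimes h$, then \eqref{flip} gives:
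\begin{equation}\label{rotate}
\sum_SG_S=F*h,\qquad\sum_S\tau_SG_S=\tau(h)*F.
\end{equation}
The \textbf{divergence} of a flow is $\dv G=\hbar^{-1}\sum_S(\tau_SG_S-G_S)$.

\begin{proposition}\label{prop:flows}
Let $0\neq\bk\leq\bv$.
\begin{enumerate}[label=\emph{(\alph*)}]
\item For any flow $G$ of dimension $\bk$, there are $a_j\in\CA'_{-\bk}$ and $b_j\in\CA^+_\bk$ with $\Psi(\sum G_S)=\sum a_jb_j$ and $\Psi(\sum\tau_SG_S)=\sum b_ja_j$.
\item We have $\ct(\CA'_0)\subset\CM_\bv$. For any $a\in\CA'_{-\bk}$ and $b\in\CA^+_\bk$, there is a flow $G$ of dimension $\bk$ with $\ct(ab)=\sum G_S$ and $\ct(ba)=\sum\tau_SG_S$.
\item For any flow, $\dv G\in\CM_\bv$ and $\Psi(\dv G)\in\hbar^{-1}[\CA,\CA]$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) We may assume that $\eta=F_{\mathbf{g}}\otimes F_{\mathbf{g}'}$. Take $a=\prod\mathsf{E}(g_j)\cdot D^{-V}$ and $b=\prod\mathsf{E}(\tau g_j')$, and use \eqref{rotate}.

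(b) Let $X\in\CA'_0$. By \eqref{triangular}, $XD^V$ is a sum of products of operators of the form $\sum_Sg(x_S;x_{V\setminus S})\phi(S^\circ,V\setminus S)D^S$, of which only the first is framed. The terms of such a product with total shift $D^V$ are indexed by decompositions $V=S_1\sqcup\dots\sqcup S_r$. A pair of indices $c\in S_j^\circ$, $c'\in S_{j'}$ with $j<j'$ contributes:
$$
\phi_{cc'}(x_c-x_{c'})\,\phi_{c'c}(x_{c'}-x_c-\hbar)=\zeta_{cc'}(x_c-x_{c'}).
$$
The remaining factor is a fixed polynomial, symmetric in each block. So $\ct X\in\CM_\bv$.

For $X=ab$, the supports force the contributing shifts of $b$ to be of the form $D^S$. Let $G_S$ be the sum of the terms with a given $S$. Then $S$ is the union of the last few blocks, so $(G_S)$ is a flow. Explicitly, $G_S=a_{-\ve_S}\cdot\tau_S^{-1}(b_{\ve_S})$, while the corresponding term of $\ct(ba)$ is $b_{\ve_S}\cdot\tau_S(a_{-\ve_S})=\tau_SG_S$.

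(c) By (a), $\Psi(\hbar\dv G)$ is a sum of commutators, so it equals $\hbar Y$ for some $Y\in\CA'_0$. Then $\dv G=\ct Y$ lies in $\CM_\bv$ by (b), and $\Psi(\dv G)=Y$.
\end{proof}

\section{The shuffle algebra and degrees at infinity}\label{sec:degree}

\subsection{}
All functions in this Section are rational, and their denominators are products of forms $x_a-x_b+c$ with $a\neq b\in\hV$ and $c\in R$. A \textbf{partition} $\pi$ is a decomposition $\hV=B_0\sqcup B_1\sqcup\dots\sqcup B_k$ into non-empty blocks, with $\infty\in B_0$. Put:
$$
k(\pi)=k,\qquad\zeta(\pi)=\prod_{j<j'}\zeta(B_j,B_{j'}),\qquad N(\pi)=\sum_{j<j'}N(B_j,B_{j'}).
$$
Let $F_\pi$ be obtained from $F$ by adding a new variable $y_j$ to $x_a$ for all $a\in B_j$, where $y_0=0$. Let $\deg_\pi F$ be the total degree of $F_\pi$ in $y_1,\dots,y_k$, and set $e_\pi(F)=\deg_\pi F-N(\pi)$. Reordering $B_1,\dots,B_k$ only renames the variables $y_j$. By \eqref{flip}, it does not change the top degree part of $\zeta(\pi)_\pi$.

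\begin{definition}\label{def:weight}
A function $F$ has \textbf{weight} $\leq\nu$ if $e_\pi(F)\leq\nu-k(\pi)$ for all $\pi$. Its \textbf{symbol} $\sigma_\pi F$ in weight $\nu$ is then the homogeneous part of $F_\pi$ of degree $N(\pi)+\nu-k(\pi)$ in $y$. It has \textbf{depth} $\leq k$ if $\sigma_\pi F=0$ whenever $k(\pi)>k$.

Let $\CP_\nu\subset\CM_\bv$ consist of the elements of weight $\leq\nu$, and let $\CP_\nu^\circ\subset\CP_\nu$ consist of those of depth $\leq0$. We set $L=L_\bv=\CP_0$ and $\CC=\CP_0^\circ$.
\end{definition}

Thus $\CC$ consists of those $F\in\CM_\bv$ with $\deg_\pi F<N(\pi)-k(\pi)$ for every non-trivial $\pi$. The $\CP_\nu$ exhaust $\CM_\bv$. For $\nu\geq1$ the symbol at the trivial partition vanishes, so $\CP^\circ_\nu=\CP_{\nu-1}$. The weight and depth of a flow are those of the functions $G_S$.

A function is \textbf{of type} $\rho$ if it equals $\Theta\,\zeta(\rho)$, where each factor in the denominator of $\Theta$ involves a single block of $\rho$. For example, $G_S$ is of type $(\hV\setminus S,S)$.

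\begin{lemma}\label{lem:type}
Let $G$ be of type $\rho$, and let $\pi'$ be the common refinement of $\pi$ and $\rho$. Then $e_\pi(G)\leq e_{\pi'}(G)$. In particular, the weight of $G$ may be checked on refinements of $\rho$, and $\sigma_\pi G=0$ unless $\pi$ refines $\rho$.
\end{lemma}

\begin{proof}
Let $N'$ be the sum of $N_{ab}$ over the pairs separated by both $\pi$ and $\rho$. Then:
$$
\deg_\pi\zeta(\rho)=N',\qquad\deg_{\pi'}\zeta(\rho)=N(\rho),\qquad N(\pi')=N(\pi)+N(\rho)-N'.
$$
So we must show that $\deg_\pi\Theta\leq\deg_{\pi'}\Theta$. Now $\Theta_\pi$ is a linear specialization of $\Theta_{\pi'}$. The degree of the denominator is unchanged, because two indices in one block of $\rho$ are separated by $\pi$ if and only if they are separated by $\pi'$. For the last assertion, note that $k(\pi')>k(\pi)$ unless $\pi$ refines $\rho$.
\end{proof}

\begin{lemma}\label{lem:closed}
For $F\in\CM_\bv$, each homogeneous part of $F_\pi$ is a finite sum of rational functions of $y$ times elements of $\CM\otimes\CH^{\otimes k(\pi)}$, with the tensor factors placed on the blocks of $\pi$. The analogous statement holds for elements of $\CH$, and hence for $G_S$ when $\pi$ refines $(\hV\setminus S,S)$.
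\end{lemma}

\begin{proof}
Group the terms of \eqref{shuffle} according to the dimensions of the intersections $S_l\cap B_j$. The letters, and the factors $\zeta$ between different blocks, expand in $y$ with coefficients that are polynomials symmetric in each $S_l\cap B_j$. The factors $\zeta$ inside a block do not involve $y$. Summing over the ways to distribute each block therefore produces a shuffle product on that block.
\end{proof}

\subsection{}
The next Lemma says that the symbols with the fewest blocks are symbols of products.

\begin{lemma}\label{lem:lift}
Let $Y$ have weight $\leq\nu$, let $r\geq1$, and assume that $\sigma_{\pi'}Y=0$ whenever $k(\pi')<r$. Let $k(\pi)=r$, and let $f(y)$ be the part of degree $\nu-r$ of $(Y/\zeta(\pi))_\pi$.
\begin{enumerate}[label=\emph{(\alph*)}]
\item $f$ is a polynomial in $y$.
\item Let $c_j$ be the average of the $x_a$ for $a\in B_j$, and put $Y^\pi=f(c_1,\dots,c_r)\zeta(\pi)$. Then $Y^\pi$ has weight $\leq\nu$, and $\sigma_\pi Y^\pi=\sigma_\pi Y$. Moreover, $\sigma_{\pi'}Y^\pi=0$ if $\pi'$ does not refine $\pi$, or if $\sigma_{\pi'}Y=0$.
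\end{enumerate}
\end{lemma}

\begin{proof}
Put $Z=Y/\zeta(\pi)$.

(a) The only possible poles of $f$ are at $y_j=y_{j'}$ for $0\leq j<j'$. Let $\bar\pi$ be obtained by merging $B_j$ and $B_{j'}$. Since $\sigma_{\bar\pi}Y=0$, we have $\deg_{\bar\pi}Z=e_{\bar\pi}(Y)\leq\nu-r$. Use as coordinates $s=y_{j'}-y_j$ and the variables $\bar y$ of $\bar\pi$. Write $Z_\pi=U/(U_1U_2)$, where $U_1$ is the product of those linear factors of the denominator that do not involve $\bar y$. Let $n=\deg_sU_1$.

The polynomial $U$ has degree at most $\nu-r+\deg U_2$ in $\bar y$. So its part of total degree $\nu-r+\deg U_2+n$ is divisible by $s^n$. The top degree part of $U_2$ is prime to $s$, so $f$ has no pole at $s=0$.

(b) Translating the variables of $B_j$, for $j\geq1$, has the same effect on $Z_\pi$ as translating $y_j$. It therefore fixes the top degree part $f$. Hence $f(c)_\pi=f(c+y)$, which gives $\sigma_\pi Y^\pi=\sigma_\pi Y$.

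Since $Y^\pi$ is of type $\pi$, Lemma \ref{lem:type} reduces the other assertions to the inequality $\deg_{\pi'}f(c)\leq\deg_{\pi'}Z$ for refinements $\pi'$ of $\pi$. Let $y'$ be the variables of $\pi'$, and regard $y$ as generic constants. Then $Z(x+y'+sy)$ has total degree $d=\deg_{\pi'}Z$ in $(y',s)$. If $f\neq0$, its leading coefficient in $s$ is the coefficient of $s^{\nu-r}$, namely $f(y)$ with $x$ replaced by $x+y'$. The denominator is a product of linear forms, so this coefficient has degree at most $d-(\nu-r)$ in $y'$. Substituting $y=c$ raises that degree by at most $\nu-r$.
\end{proof}

\begin{proposition}\label{prop:euler}
Let $F\in\CP_\nu$.
\begin{enumerate}[label=\emph{(\alph*)}]
\item If $\nu\geq1$, there is a flow $G$ of weight $\leq\nu$ with $F-\sum_SG_S\in\CP_{\nu-1}$.
\item There is a flow $G=G(F)$ of weight $\leq\nu+1$, depending $R$-linearly on $F$, such that:
\begin{equation}\label{euler}
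x_aF-\sum_{S\ni a}G_S\quad\text{has weight }\leq\nu\text{ for all }a\in V.
\end{equation}
If $F$ has depth $\leq k$, then so does $G$. If $F\in\CP^\circ_\nu$, then $G=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove (b) first. Start from $G=0$, let $Y_a$ be the difference in \eqref{euler}, and take its symbols in weight $\nu+1$. As long as $G$ is a flow of weight $\leq\nu+1$, Lemma \ref{lem:type} gives:
\begin{equation}\label{blocksymbol}
\sigma_\pi Y_a=y_j\,\sigma_\pi F-\sum_{S\supset B_j}\sigma_\pi G_S\qquad(a\in B_j).
\end{equation}
This depends only on the block of $a$, and it vanishes for $j=0$.

Suppose that $r\geq1$, and that all these symbols vanish for $k(\pi)<r$. This holds at the start for $r=1$. For every ordered partition $\pi=(B_0,\dots,B_r)$, pick $a\in B_r$ and add $Y_a^\pi/(r-1)!$ to $G_{B_r}$. The result is independent of the choice of $a$, and the construction commutes with $W$. By \eqref{blocksymbol} and Lemma \ref{lem:closed}, $Y_a^\pi/\zeta(\pi)$ lies in $\CM\otimes\CH^{\otimes r}$. Summing over $B_0,\dots,B_{r-1}$ multiplies the first $r$ tensor factors, so the new $G$ is again a flow.

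By Lemma \ref{lem:lift}(b), the new flow has weight $\leq\nu+1$, and the new $Y_a$ have vanishing symbols for $k(\pi)\leq r$. Here we use that a given block comes last in $(r-1)!$ orderings. If the old $G$ and $Y_a$ have depth $\leq k$, so do the new ones. After $|V|$ steps all symbols vanish, which is \eqref{euler}. If $F\in\CP_\nu^\circ$, nothing is ever added.

For (a), run the same induction on the single function $Y=F-\sum G_S$ in weight $\nu$, adding $Y^\pi/r!$ to $G_{B_r}$.
\end{proof}

\begin{proposition}\label{prop:casimir}
A flow of weight $\leq\nu+1$ has divergence in $\CP_\nu$. The resulting operator:
$$
K_\nu:\CP_\nu\to\CP_\nu,\qquad K_\nu F=\dv G(F)
$$
preserves the filtration by depth. If $F$ has depth $\leq k$ and $k(\pi)=k$, then:
\begin{equation}\label{eigen}
\sigma_\pi(K_\nu F)=(\nu+N(\pi))\,\sigma_\pi F.
\end{equation}
\end{proposition}

\begin{proof}
Fix $\pi$ and $S$. If $S$ is a union of blocks of $\pi$, then $\tau_S$ acts on $(G_S)_\pi$ by adding $\hbar$ to the corresponding $y_j$. So $\hbar^{-1}(\tau_S-1)$ lowers the degree by one, and acts on the symbol as $\sum_{B_j\subset S}\partial_{y_j}$.

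Otherwise, the common refinement of $\pi$ and $(\hV\setminus S,S)$ has more blocks than $\pi$. By Lemma \ref{lem:type}, both $G_S$ and $\tau_SG_S$ then satisfy $e_\pi\leq\nu-k(\pi)$. This inequality is strict if $G$ has depth $\leq k(\pi)$.

Together with Proposition \ref{prop:flows}(c), this proves the first assertion. Now let $G=G(F)$, with $F$ of depth $\leq k(\pi)$. Only unions of blocks contribute to the symbol, so \eqref{euler} and \eqref{blocksymbol} give:
$$
\sigma_\pi(K_\nu F)=\sum_{j\geq1}\partial_{y_j}\sum_{S\supset B_j}\sigma_\pi G_S=\sum_{j\geq1}\partial_{y_j}(y_j\,\sigma_\pi F).
$$
Since $\sigma_\pi F$ is homogeneous of degree $N(\pi)+\nu-k(\pi)$, the right-hand side equals $(\nu+N(\pi))\sigma_\pi F$. This gives both remaining assertions.
\end{proof}

\begin{corollary}\label{cor:casimir}
Assume that the theory is good. Then $K_\nu$ kills $\CP^\circ_\nu$, and it is annihilated on $\CP_\nu/\CP^\circ_\nu$ by a polynomial whose roots are integers $\geq2$. Consequently:
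$$
\CP_\nu=\CP^\circ_\nu\oplus K_\nu\CP_\nu,\qquad\CM_\bv=\CC+\{\text{divergences}\}.
$$
\end{corollary}

\begin{proof}
For a non-trivial partition, goodness gives:
\begin{equation}\label{positive}
N(\pi)=\frac12\sum_{j}N(B_j,\hV\setminus B_j)\geq k(\pi)+1\geq2.
\end{equation}
By \eqref{eigen} and descending induction on depth, the product of the operators $K_\nu-\nu-N(\pi)$ over all non-trivial $\pi$ maps $\CP_\nu$ into $\CP_\nu^\circ$. This product is a polynomial in $K_\nu$ with non-zero constant term, which gives the direct sum. The last equality follows by induction on $\nu$.
\end{proof}

\subsection{}
We end this Section with a statement that holds for every $\bv$, good or not.

\begin{proposition}\label{prop:free}
After tensoring with $\BF$, the shuffle product induces an isomorphism $\bigoplus_{\bl\leq\bv}L_\bl\otimes\CH_{\bv-\bl}\to\CM_\bv$.
\end{proposition}

\begin{proof}
We work over $\BF$. By Proposition \ref{prop:euler}(a), we may choose subspaces $L'_\bl\subset L_\bl$ complementary to $\CM*\CH_{>0}$ in $\CM_\bl$. By induction on the dimension, $L'\otimes\CH\to\CM$ is surjective.

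For $\bl\neq\bv$, take $\pi=(\widehat{T},S)$ with $\dim T=\bl$. Let $\Delta_\bl(F)$ be the coefficient of $y^0$ in the expansion of $(F/\zeta(\pi))_\pi$ at $y=\infty$. It lies in $\CM_\bl\otimes\CH_{\bv-\bl}$ by Lemma \ref{lem:closed}, and we project it to $L'_\bl\otimes\CH_{\bv-\bl}$ along $\CM*\CH_{>0}$. Note that $\Delta_\bl$ vanishes on $L_\bv$.

Let $\ell\in L'_{\bl'}$ and $h\in\CH$. The terms of $\ell*h$ in which $h$ receives a variable from $T$ are killed by the projection. Hence $\Delta_\bl(\ell*h)=0$ unless $\bl'\geq\bl$, and $\Delta_\bl(\ell*h)=\ell\otimes h$ if $\bl'=\bl$. Given a non-zero element of $L'\otimes\CH_{>0}$, choose $\bl$ maximal among the dimensions occurring in its first factor. Then $\Delta_\bl$ does not kill its image, so this image is not in $L_\bv$. This proves both that $L'\otimes\CH\to\CM$ is injective and that $L'=L$.
\end{proof}

\section{Twists of the trace and differential equations}\label{sec:twist}

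\subsection{}
If $X\in\CA_\bk$, then $\hbar^{-1}[X,\sum_{a\in V_i}x_a]=k_iX$. So $\CT$ is a quotient of $\CA_0$. We will prove the following.

\begin{theorem}\label{thm:main}
For a good theory, $\Psi$ induces an isomorphism $\CC\to\CT$.
\end{theorem}

To construct enough traces, we deform the trace condition. For $a\in\CA_{-\bk}$ and $b\in\CA_\bk$ with $|\bk|\geq0$, put:
$$
\langle a,b\rangle=ab-z^{|\bk|}ba.
$$
Let $\CR\subset\CA_0\otimes_R\BF[z]$ be the $\BF[z]$-span of these elements. Define:
$$
\CT_z=\frac{\CA_0\otimes_R\BF[z^{\pm1}]}{\CR[z^{-1}]},\qquad
\CU_z=\frac{\CM_\bv\otimes_R\BF[z^{\pm1}]}{\big(F*h-z^{|\bk|}\tau(h)*F\big)},
$$
where the relations on the right are imposed for all $h\in\CH_\bk$ and $F\in\CM_{\bv-\bk}$. The fiber of $\CT_z$ at $z=1$ is $\CT\otimes_R\BF$. By Proposition \ref{prop:flows}(a), $\Psi$ induces a map $\CU_z\to\CT_z$. By \eqref{rotate}, any flow satisfies:
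\begin{equation}\label{pole}
(z^{-|\bk|}-1)\sum_{\dim S=\bk}G_S=\hbar\dv G^\bk\qquad\text{in }\CU_z.
\end{equation}

\begin{proposition}\label{prop:onto}
The maps $P\to\CT$ and $P\otimes_R\BF[z^{\pm1}]\to\CT_z$ are surjective.
\end{proposition}

\begin{proof}
By induction on height, it suffices to show that every element of $\CG_\lambda$ is the leading term of a relation, whenever $\lambda\neq0$ is dominant and $\dim\lambda=0$. Let $\bk=\dim\lambda^+$, and fix $i$ with $k_i>0$. Let $C^\pm\subset A_\lambda$ be the subring of polynomials that involve only the variables in the support of $\lambda^\pm$. Consider the surjection:
$$
\ev:\widehat{A}=C^-\otimes_RC^+\otimes_RR[p_{j,n}]_{j\in I,\,n\geq1}\to A_\lambda,\qquad p_{j,n}\mapsto\sum_{a\in V_j}x_a^n.
$$
Let $\gamma$ be the $C^-\otimes C^+$-linear automorphism of $\widehat{A}$ given by:
$$
\gamma(p_{j,n})=p_{j,n}+\sum_{a\in V_j}\big((x_a+\hbar\lambda_a^+)^n-x_a^n\big).
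$$
The last sum lies in $\hbar C^+$.

Take $f^\pm\in C^\pm$ and $q\in P$. Choose $a,b\in\CA$ with leading terms $qf^-\theta_{\lambda^-}$ and $f^+\theta_{\lambda^+}$. Then $ab$ and $ba$ have leading terms $q(x)f^-f^+\theta_\lambda$ and $q(x+\hbar\lambda^+)f^-f^+\theta_\lambda$. So it is enough to prove that the maps:
$$
\ev\circ\hbar^{-1}(1-\gamma)\quad\text{over }R,\qquad\qquad\ev\circ(1-z^{|\bk|}\gamma)\quad\text{over }\BF[z^{\pm1}]
$$
are surjective.

We have $\gamma(p_{i,1})=p_{i,1}+\hbar k_i$. The other $p_{j,n}$ become $\gamma$-invariant after subtracting suitable $C^+$-multiples of $p_{i,1}$. So $\gamma$ is a shift in one polynomial variable, and $\hbar^{-1}(1-\gamma)$ is surjective.

The image of the second map contains $\ev(J)$, where $J\subset\widehat{A}\otimes\BF$ is the ideal $\sum_{n\in\BZ}\gamma^n(\ker\ev)$. Suppose that $J$ is proper. The quotient by $J$ is finitely generated, so it has a point over $\overline{\BF}$. Composing this point with any $\gamma^n$ gives a point of $A_\lambda$. Taking the generating series of the $p_{i,m}$, we find $x_a\in\overline{\BF}$ such that:
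$$
\prod_{a\in V_i}(s-x_a)\cdot\Big(\prod_{a\in V_i}\frac{s-x_a-\hbar\lambda_a^+}{s-x_a}\Big)^{n}
$$
is a polynomial in $s$ for every $n$. The fraction equals $1-\hbar k_i/s+\dots$ near infinity, so it is non-constant and has a pole. This is a contradiction for large $n$. Hence $J$ is the unit ideal.
\end{proof}

\subsection{}
We now compare $\CU_z$ and $\CT_z$ near $z=0$, working over $\BF$. Let $\CE$ be the quotient of $\bigoplus_{|\bk|>0}\CA_{-\bk}\otimes_\BF\CA_\bk$ by the relations:
$$
ab\otimes c=a\otimes bc\qquad\text{whenever }\deg a<0<\deg c.
$$
Let $\CE'\subset\CE$ be spanned by the tensors $a\otimes b$ with $a\in\CA'$ and $b\in\CA^+$. We postpone the proof of the following to Subsection \ref{sub:straight}.

\begin{lemma}\label{lem:straight}
The multiplication map $\CE/\CE'\to\CA_0/\CA_0'$ is injective.
\end{lemma}

\begin{proposition}\label{prop:generic}
The maps $L\otimes_R\BF(z)\to\CU_z\otimes\BF(z)\to\CT_z\otimes\BF(z)$ are isomorphisms.
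\end{proposition}

\begin{proof}
The first map is surjective by \eqref{pole}, Propositions \ref{prop:euler}(a) and \ref{prop:casimir}, and induction on weight. The second is surjective by Proposition \ref{prop:onto}. We will construct a left inverse to their composition. All modules below are taken over $\BF$.

By Proposition \ref{prop:free} and $z$-adic recursion, there is a unique linear map $\chi:\CM_\bv\to L[[z]]$ such that:
$$
\chi(\ell)=\ell\quad(\ell\in L_\bv),\qquad\chi(\ell*h)=z^{|\bk|}\chi(\tau(h)*\ell)\quad(\ell\in L_{\bv-\bk},\ h\in\CH_\bk,\ \bk\neq0).
$$
Put $\epsilon(F,h)=\chi(F*h)-z^{|\bk|}\chi(\tau(h)*F)$ for $h\in\CH_\bk$. The definition of $\chi$ gives:
$$
\epsilon(\ell*h',h)=-z^{|\bk|}\,\epsilon(\tau(h)*\ell,h').
$$
So all values of $\epsilon$ are divisible by arbitrarily high powers of $z$, and hence vanish. Thus $\chi$ factors through $\CU_z$.

It remains to show that $\chi\circ\ct$ kills $\CR\cap\CA_0'[z]$, since then $\chi$ kills the kernel of $\CU_z\to\CT_z$.

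\begin{claim}\label{claim:E}
The assignment $a\otimes b\mapsto\langle a,b\rangle$ defines a surjection $\CE\to\CR/z\CR$.
\end{claim}

Indeed, if $\deg a<0<\deg c$, then:
$$
\langle a,bc\rangle-\langle ab,c\rangle=
\begin{cases}
z^{\deg c}\langle ca,b\rangle&\text{if }\deg b\geq0,\\
-z^{-\deg a}\langle b,ca\rangle&\text{if }\deg b\leq0,
\end{cases}
$$
so the map is well-defined. For surjectivity, we must treat commutators of elements of degree $0$. By \eqref{triangular}, any such element is a sum of an element of $P$ and of products $b_-b_+$ with $\deg b_+>0$. We have $[P,P]=0$ and $[a,b_-b_+]=\langle ab_-,b_+\rangle-\langle b_-,b_+a\rangle$, which proves the Claim.

Let $\CR'$ be the $\BF[z]$-span of the $\langle a,b\rangle$ with $a\in\CA'$, $b\in\CA^+$ and $\deg b>0$. Take $X\in\CR\cap\CA'_0[z]$, and lift its class in $\CR/z\CR$ to $\CE$. The product of this lift is $X|_{z=0}\in\CA'_0$, so the lift lies in $\CE'$ by Lemma \ref{lem:straight}. Thus $X=X'+zX_1$, with $X'\in\CR'$ and $X_1\in\CR\cap\CA'_0[z]$.

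By Proposition \ref{prop:flows}(b), $\ct X'$ is a relation of $\CU_z$. So $\chi(\ct X)=z\,\chi(\ct X_1)$. Repeating the argument gives $\chi(\ct X)=0$.
\end{proof}

\subsection{}
We can now prove the main result of this Section.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The map $\Psi:\CM_\bv\to\CT$ is surjective by Proposition \ref{prop:onto}, and it kills divergences by Proposition \ref{prop:flows}(c). By Corollary \ref{cor:casimir}, $\CC\to\CT$ is surjective. Since $\CC$ is torsion-free, injectivity will follow once we extend every functional on $\CC\otimes\BF$ to $\CT\otimes\BF$.

Let $p=\sum_{a\in V}x_a$. The operator $\nabla=\hbar z\partial_z+p$ descends to $\CU_z$, because:
$$
\nabla\sum_S\big(G_S-z^{|S|}\tau_SG_S\big)=\sum_S\big(pG_S-z^{|S|}\tau_S(pG_S)\big).
$$
Embed $\BF(z)$ into $\BF((t))$ by $z=e^t$. We call an $\BF[z^{\pm1}]$-linear map $\psi:\CU_z\to\BF((t))$ horizontal if $\psi\circ\nabla=\hbar\partial_t\circ\psi$. By Proposition \ref{prop:generic}, $\psi$ is freely determined by its restriction to $L$. It is horizontal if and only if $\psi(pF)=\hbar\partial_t\psi(F)$ for all $F\in L$, and this equation then holds for all $F\in\CM_\bv$.

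Let $F\in\CP_\nu$ and $G=G(F)$. Summing \eqref{euler} over $a$ shows that $pF-\sum_S|S|G_S\in\CP_\nu$. By \eqref{pole}, in $\CU_z\otimes\BF(z)$ we have:
$$
pF\in\hbar\sum_\bk\frac{|\bk|}{z^{-|\bk|}-1}\dv G^\bk+\CP_\nu.
$$
Each fraction equals $-t^{-1}+O(1)$, and each $\dv G^\bk$ lies in $\CP_\nu$. So the equation $\psi(pF)=\hbar\partial_t\psi(F)$ takes the form:
\begin{equation}\label{ode}
t\partial_t\,\psi(F)+\psi(K_\nu F)=t\sum_jf_j(t)\,\psi(F_j),
\end{equation}
where the finitely many $f_j\in\BF[[t]]$ and $F_j\in\CP_\nu$ do not depend on $\psi$.

Take a functional on $\CC\otimes\BF$. Extend it to a functional $\psi_0$ on $L\otimes\BF$ which vanishes on $K_0L$. By Corollary \ref{cor:casimir}, $K_0+n$ is invertible for all $n\geq1$. So equation \eqref{ode} for $\nu=0$ can be solved recursively by a power series $\psi|_L=\sum_{n\geq0}\psi_nt^n$. This gives a horizontal map $\psi$.

We claim that $\psi(\CP_\nu)\subset\BF[[t]]$ for all $\nu$. Let $\nu\geq1$, and assume this for $\nu-1$. By \eqref{pole} and Propositions \ref{prop:euler}(a) and \ref{prop:casimir}, $\psi$ has at most simple poles on $\CP_\nu$. Its residue is a functional $\psi_{-1}$ on $\CP_\nu/\CP_{\nu-1}$. The coefficient of $t^{-1}$ in \eqref{ode} says that $\psi_{-1}\circ(K_\nu-1)=0$. By Corollary \ref{cor:casimir}, $K_\nu-1$ is invertible on this quotient. Hence $\psi_{-1}=0$, as claimed.

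By Proposition \ref{prop:generic}, $\psi$ factors through $\CT_z$. It takes values in $\BF[[t]]$ on all of $\CT_z$, because $\CU_z\to\CT_z$ is surjective. Setting $t=0$ gives the required functional on $\CT\otimes\BF$.
\end{proof}

\subsection{}\label{sub:straight}
It remains to prove the straightening Lemma.

\begin{proof}[Proof of Lemma \ref{lem:straight}]
By \eqref{triangular} and the relations of $\CE$, this space is spanned by tensors $a\otimes b$ with $a\in\CA^-$. Let $\CE_n$ be the span of those for which the heights of $a$ and $b$ add up to at most $n$. Put $\CG^-=\bigoplus_{\kappa\leq0}\CG_\kappa$, and let $\CG^-_{<0}$ be its ideal spanned by the $\CG_\kappa$ with $\kappa\neq0$. The module:
$$
\CG^-_{<0}\otimes_{\CG^-}\CG=\bigoplus_\lambda\CE(\lambda)
$$
is graded by dominant vectors, with $\CG_\kappa\otimes\CG_\mu$ in degree $\kappa+\mu$. The quotient $\CE_n/\CE_{n-1}$ is a quotient of the sum of the $\CE(\lambda)$ with $\hgt\lambda=n$ and $\dim\lambda=0$. We will show that:
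\begin{enumerate}[label=(\roman*)]
\item if $\lambda\geq-1$, then the image of $\CE(\lambda)$ is represented by elements of $\CE'$;
\item if $\min\lambda\leq-2$, then the multiplication map $\CE(\lambda)\to\CG_\lambda$ is injective.
\end{enumerate}
These facts suffice. Indeed, suppose that an element of $\CE_n$ has product in $\CA'$. By (ii), its components with $\min\lambda\leq-2$ vanish. By (i), it lies in $\CE'+\CE_{n-1}$, and we conclude by induction on $n$.

By \eqref{factor}, we may move all but one column of $\kappa$ to the right. So $\CE(\lambda)$ is spanned by the spaces $\CG_{-\ve_S}\otimes\CG_\mu$. Moving $\CG_{\mu^-}$ to the left, we may replace such a space by $\CG_\kappa\otimes\CG_{\mu^+}$, where $\kappa=\mu^--\ve_S$. For each index $a$, either $\kappa_a=\lambda_a$, or else $\kappa_a\geq-1$ and $\lambda_a\geq0$. If $\lambda\geq-1$, it follows that $\kappa\geq-1$, which proves (i).

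Now let $\min\lambda\leq-2$. Then $\kappa$ and $\lambda$ attain the same minimum, on the same set $B$. So $\beta=-\ve_B$ is a column of $\kappa$, and we may move the other columns of $\kappa$ to the right. Thus $\CE(\lambda)$ is a quotient of:
$$
\CG_\beta\otimes_P\CG_\xi=\theta_\beta\,(A_\beta\otimes_PA_\xi)\,\theta_\xi,\qquad\xi=\lambda-\beta.
$$
Let $B'\supset B$ be the set on which $\xi$ is minimal. Since $\min\xi\leq-1$, the vector $\beta'=-\ve_{B'}$ is a column of $\xi$.

The inclusion $A_{\beta'}\subset A_{\beta+\beta'}$ relaxes symmetry only among the variables in $B'$. The inclusion $A_{\beta'}\subset A_\xi$ does so only among the variables outside $B'$. Therefore $A_\lambda=A_{\beta+\beta'}\otimes_{A_{\beta'}}A_\xi$. Hence the kernel of $A_\beta\otimes_PA_\xi\to A_\lambda$ is generated over $A_\xi$ by the kernel of the surjection $A_\beta\otimes_PA_{\beta'}\to A_{\beta+\beta'}$.

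Let $\sum_jq_j\otimes q_j'$ lie in the latter kernel, and let $f\in A_\xi$. By \eqref{factor}, we may write $f\theta_\xi=\sum_lb_lc_l$ with $b_l\in\CG_{\beta'}\subset\CG^-$ and $c_l\in\CG_{\xi-\beta'}$. In $\CE(\lambda)$ we then have:
$$
\sum_j\theta_\beta q_j\otimes q_j'f\theta_\xi=\sum_l\theta_\beta\Big(\sum_jq_jq_j'\Big)b_l\otimes c_l=0.
$$
This proves (ii).
\end{proof}

\section{Intersection cohomology and special parameters}\label{sec:ih}

\subsection{}
Let $\CH^+$ be the algebra defined like $\CH$, but for the quiver $Q^+$, with the variables of color $\infty$ left free. Multiplication by $\hbar^{|\bn|}\delta$ in dimension $\bn$ identifies $\CH^+$ with the integral shuffle algebra of \cite{JN2}, up to signs in the product that depend only on dimension vectors. Indeed, it takes letters to the generators $e_{\bn,g}$ of \emph{loc.\ cit.}, and it takes $\zeta$ to the kernel used there, up to sign. Over $\BF$, this algebra is cut out by the additive form of the wheel conditions of \cite{N}.

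We have $\CH^+_{(\bk,0)}=\CH_\bk$. Setting $x_\infty=0$ identifies the translation invariant part of $\CH^+_{(\bl,1)}$ with $\CM_\bl$, and $\CH^+_{(\bl,1)}=\CM_\bl[x_\infty]$.

Let $\fg^T$ be the BPS Lie algebra of the tripled quiver of $Q^+$ with its cubic potential, equivariant for the torus with parameters $\hbar,u_e$. We need two known results about it. The genericity assumptions of \cite{JN2} hold here, because our parameters are independent.

\begin{theorem}\label{thm:jn}
\emph{(\cite{JN2}, building on \cite{JN1}; see \cite[Subsections 1.2 and 1.4]{JN2})} The algebra $\CH^+$ is the loop-nilpotent cohomological Hall algebra of $Q^+$, up to the signs above. Its BPS Lie algebra $\fg\subset\CH^+$ equals $\hbar\fg^T$. It consists of those $F$ such that:
\begin{equation}\label{jnbound}
\deg_yF(x_{B_1}+y_1,\dots,x_{B_m}+y_m)\leq\frac{1-m}2+\sum_{j<j'}N(B_j,B_{j'})
\end{equation}
for every decomposition of the variables into $m\geq1$ non-empty blocks. The $R$-module $\fg$ is free, and the PBW map $\mathrm{Sym}(\fg[u])\to\CH^+$ is an isomorphism of $R$-modules.
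\end{theorem}

\begin{theorem}\label{thm:dhs}
\emph{(\cite{D,DHS})} The non-equivariant BPS Lie algebra $\fg^T\otimes_R\BC$ is the positive half of a generalized Kac--Moody algebra. Suppose that the preprojective algebra of $Q^+$ has a simple module of dimension $\bn$. Then the space of generators in dimension $\bn$ is, up to a shift of grading, the intersection cohomology of the variety of semisimple modules of dimension $\bn$.
\end{theorem}

For $\bn=(\bv,1)$, this variety is $X_H$. By \cite[Theorem 1.2 and Corollary 5.7]{CB}, a simple module of this dimension exists if and only if \eqref{good} holds.

\begin{theorem}\label{thm:ih}
For a good theory, $\CT$ is a free graded $R$-module, and:
$$
HP_0(X_C)=\CT\otimes_R\BC\cong IH^*(X_H)
$$
as graded vector spaces, where $x_a$, $\hbar$ and $u_e$ have cohomological degree $2$.
\end{theorem}

\begin{proof}
We first check that $\fg_{(\bl,1)}=L_\bl$. The case $m=1$ of \eqref{jnbound} says that $F$ is translation invariant. The other cases then read $e_\pi(F)\leq-k(\pi)/2$, which holds on $L_\bl$. Conversely, suppose that $F\in\CM_\bl$ has least weight $\nu\geq1$. Choose a non-zero symbol with the fewest blocks, at a partition $\pi$. Then $k(\pi)\geq1$, and Lemma \ref{lem:lift}(a) gives $e_\pi(F)\geq0$. This violates \eqref{jnbound}.

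In particular, $L$ is free. By Corollary \ref{cor:casimir}, $\CC$ is a graded direct summand of $L$. So $\CC\cong\CT$ is free.

Write $\{h,\ell\}=\hbar^{-1}(h*\ell-\ell*h)$ for $h\in\fg_{(\bk,0)}$ and $\ell\in L_{\bv-\bk}$. Up to sign, this is the bracket of $\fg^T=\hbar^{-1}\fg$. Indeed, the signs in the product could only turn that bracket into an anticommutator, and $h*\ell+\ell*h$ violates \eqref{jnbound} when $h\otimes\ell\neq0$.

Let $L''\subset L$ be the span of all such brackets. Since $\tau(h)=h$, they are divergences, so they vanish in $\CT$. By Theorem \ref{thm:main}, the kernel of $L\to\CT$ is $K_0L$. Hence $L''\subset K_0L$.

For the opposite inclusion, consider a flow of dimension $\bk$ and weight $\leq1$, given by $\eta\in\CM_{\bv-\bk}\otimes\CH_\bk$. Apply the weight bound to the partitions that subdivide only one of the two tensor factors. It shows that $\eta$ has weight $\leq0$ in the first factor, and satisfies \eqref{jnbound} in the second. So $\eta$ lies in $(L_{\bv-\bk}\otimes\fg_{(\bk,0)})\otimes\BF$. By the PBW isomorphism, $L_{\bv-\bk}\otimes\fg_{(\bk,0)}$ is a direct summand of the torsion-free module $\CM_{\bv-\bk}\otimes\CH_\bk$, so it contains $\eta$. The divergence of the flow therefore lies in $L''$. Thus $K_0L=L''$, and:
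$$
\CT\cong L/L''\cong\big(\fg^T/[\fg^T,\fg^T]\big)_{(\bv,1)}.
$$

Tensoring with $\BC$ and using Theorem \ref{thm:dhs} gives $HP_0(X_C)\cong IH^*(X_H)$, up to a shift of grading. By Proposition \ref{prop:onto}, $\CT$ has no elements of negative degree. By \eqref{positive}, the constant function $1$ lies in $\CC$, so it is non-zero in $\CT$. Both sides therefore begin in degree $0$, and the shift is zero.
\end{proof}

\subsection{}
The formation of $\CT$ commutes with specializing the parameters. For a smooth affine symplectic variety $X$, we have $HP_0(X)\cong H^{\dim X}(X)$ by \cite{B}. So the freeness of $\CT$ has the following consequence.

\begin{corollary}\label{cor:special}
Assume that the theory is good.
\begin{enumerate}[label=\emph{(\alph*)}]
\item For any specialization $\CA_\xi$ of $\CA$ with $\hbar\neq0$, we have $\dim HH_0(\CA_\xi)=\dim IH^*(X_H)$.
\item For any mass deformation $X_u$ of $X_C$, we have $\dim HP_0(X_u)=\dim IH^*(X_H)$.
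\item If some $X_u$ is smooth and symplectic, then $\dim HP_0(X_C)=\dim H^{\dim X_u}(X_u)$.
\end{enumerate}
\end{corollary}

A smooth Poisson deformation of a conical symplectic singularity is diffeomorphic to any of its projective symplectic resolutions \cite{Na}. So (c) is the equality of $\dim HP_0$ with the middle Betti number of a resolution, as conjectured in \cite{ES3}.

\begin{example}
Let $Q$ have one vertex and no edges, with $v=1$ and $w\geq2$. Then $\CM_\bv=R[x]$, and the divergences are the polynomials $\hbar^{-1}(f(x+\hbar)-f(x))$ with $f$ divisible by $\prod_e(x-u_e)$. The module $\CC$ consists of the polynomials of degree $\leq w-2$. Here $X_C=\BC^2/\BZ_w$, and $X_H$ is the closure of the minimal nilpotent orbit of $\mathfrak{sl}_w$. Both sides of Theorem \ref{thm:intro} have Poincar\'e polynomial $1+q^2+\dots+q^{2w-4}$.
\end{example}

\begin{example}
Let $Q$ be of type ADE. Put $\lambda=\sum_iw_i\varpi_i$ and $\mu=\lambda-\sum_iv_i\alpha_i$, and assume that $\mu$ is dominant. The left-hand side of \eqref{good} equals $(\mu,\bk)+(\bk,\bk)\geq2$, so the theory is good. By \cite{BFN2}, $X_C$ is the transversal slice to $\mathrm{Gr}^\mu$ in $\overline{\mathrm{Gr}}{}^\lambda$. Thus Theorem \ref{thm:intro} computes the graded space of Poisson traces on every such slice. In type A, this is the case of Proudfoot's conjecture that is assumed in \cite{PS}.
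\end{example}

\end{document}
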